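# Polynomial maps with wandering domains of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge2$, the Euclidean ball is a wandering Fatou component of a polynomial map of $\mathbb C^m$ that extends to an endomorphism of $\mathbb P^m$. More generally, we determine exactly which domains are Fatou components with bounded orbits of such maps: they are the components of interiors of polynomially convex compact sets. Up to scaling, all of them occur as wandering components in one finite-dimensional family. The same domains occur as bounded-orbit wandering components of holomorphic automorphisms of $\mathbb C^m$.

## 1. Introduction

The Fatou set of a holomorphic map $F$ is the largest open set on which the iterates are locally equicontinuous. Its complement is the Julia set $J(F)$. One may use the metric of $\mathbb P^m$ or that of the one-point compactification of $\mathbb C^m$; the choice will not matter. A polynomial map of $\mathbb C^m$ of degree at least two is *regular* if it extends holomorphically to $\mathbb P^m$. Its *filled Julia set* is the compact set of points with bounded orbit. We write $\widehat K$ for the polynomial hull of a compact set $K$.

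We ask which domains can be Fatou components.

### Previous results

Prescribed shapes have so far been obtained for transcendental maps. Boc Thaler [BT1] realized the ball, and other bounded regular domains with polynomially convex closure, as escaping or oscillating wandering domains of automorphisms of $\mathbb C^m$. There are analogues for entire functions of one variable [BT2, MRW]. These constructions modify the map infinitely often, farther and farther out. They need an infinite-dimensional space of maps and an unbounded orbit. In one variable the orbit must indeed be unbounded, by recent work of Prochorov–Rempe–Waterman [PRW], Drach–Pardo-Simón–Učakar [DPU] and Ye [Ye].

For endomorphisms of $\mathbb P^2$, wandering domains were discovered by Astorg, Buff, Dujardin, Peters and Raissy [ABDPR]; see also [ABTP, ABT]. Hahn and Peters [HP] found them for polynomial automorphisms of $\mathbb C^4$. Berger and Biebler [BB] found them for Hénon maps and for further endomorphisms of $\mathbb P^2$, locally densely in real parameter spaces. These existence theorems do not prescribe the shape or the topology of the component.

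### New results

Say that $F$ **realizes** a nonempty compact set $K\subset\mathbb C^m$ if

1. the sets $F^n(K)$, $n\ge0$, are pairwise disjoint and their union is bounded in $\mathbb C^m$;
2. $\partial K\subset J(F)$.

By Montel's theorem, every component of $\operatorname{int}K$ is then a Fatou component. Automorphisms of $\mathbb C^m$ and endomorphisms of $\mathbb P^m$ map Fatou components onto Fatou components, so for such maps these components are wandering.

**Theorem A.** *There is an absolute constant $d_0$ with the following property. For all $m\ge2$ and $d\ge d_0$ there is a family $(F_a)_{a\in\mathbb C^{40}}$ of regular polynomial maps of $\mathbb C^m$ of degree $d$, affine in $a$, such that every nonempty polynomially convex compact subset of the closed unit ball is realized by some $F_a$.*

**Theorem B.** *For every $m\ge2$ there is a holomorphic family $(F_a)_{a\in\mathbb C^{40}}$ of automorphisms of $\mathbb C^m$ that realizes all these sets.*

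**Theorem C.** *For $d\ge d_0$ there is a nonempty open set $\mathcal U$ in the space of degree $d$ endomorphisms of $\mathbb P^2$ with the following property. For every nonempty polynomially convex compact $K\subset\mathbb C^2$, the maps that realize a homothetic copy of $K$ are dense in $\mathcal U$.*

In particular, endomorphisms of $\mathbb P^2$ having a round ball as a wandering Fatou component are locally dense. The convexity hypothesis is optimal, so we obtain a complete characterization.

**Corollary D.** *For a bounded domain $\Omega\subset\mathbb C^m$, $m\geq2$, the following are equivalent.*

- (a) *$\Omega$ is a component of the interior of the polynomial hull of $\overline\Omega$.*
- (b) *$\Omega$ is a component of the interior of the filled Julia set of a regular polynomial map.*
- (c) *For every $d\ge d_0$, (b) holds with a map of degree $d$ for which $\Omega$ is wandering.*
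- (d) *$\Omega$ is a wandering Fatou component of an automorphism $F$ of $\mathbb C^m$, with $\bigcup_{n\ge0}F^n(\Omega)$ bounded.*
- (e) *$\Omega$ is a Fatou component of an entire map $F$ of $\mathbb C^m$, with $\bigcup_{n\ge0}F^n(\Omega)$ bounded.*

**Corollary E.** *Every smoothly bounded domain $W\Subset\mathbb R^m$, $m\ge 2$, is homotopy equivalent to a Fatou component with smooth strictly pseudoconvex boundary of an endomorphism of $\mathbb P^m$ of degree $d_0$.*

We do not estimate $d_0$. The automorphisms in Theorem B are transcendental.

### Method and credit

We build a horseshoe with forty places of quadratic tangency, called gates, each with its own parameter. Our orbits visit the gates cyclically, at geometrically growing times. This way of satisfying infinitely many conditions with finitely many parameters is due to Berger and Biebler [BB], who developed a scenario of Colli and Vargas [CV]. We also use the implicit representations of Palis and Yoccoz [PY], and a complex gap lemma in the spirit of [Bu, Bi]. We prove the versions we need.

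In [BB] the rescaled transitions between tangencies degenerate to a one-dimensional map. Our main new step, Proposition 4, keeps them invertible and makes them approximate a *freely chosen* sequence of quadratic Hénon maps, with summable errors. Universality of compositions of Hénon-like maps is an idea of Turaev [Tu]; here we get what we need from Andersén–Lempert theory [AL, Fo]. We use it to expel a sequence of points accumulating on $\partial K$ while retaining $K$. Marking the boundary by such a sequence is the device of [BT1].

## 2. Admissible families

We use the maximum norm on vectors. Write $D(p,r)$ for an open disc, $D_r=D(0,r)$, $D=D_1$, and $\Delta_r=D_r^m$.

Put $k=m-2$. Points of $\mathbb C^m$ are written $(t,x,y)$, where $t=(t_i)_{i\in\mathbb Z/k}$. If $m=2$, then $t$ is absent and all linear forms in $t$ are zero. Set
$$\mu=2^{-5},\qquad \rho=\mu^2,\qquad (St)_i=\mu t_{i+1}.$$

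We use a finite alphabet. Each letter $e$ has a centre $p_e\in\mathbb C$, and there are three kinds of letters.

* **Digits.** Their centres are the points of $2.1\rho(\mathbb Z+i\mathbb Z)\cap D_{0.92}$. Their multipliers are $(\lambda_e,\tau_e)=(\rho,\rho)$. Every point of $\overline D_{0.9}$ is within $1.49\rho$ of the centre of a digit.
* **Tuning letters** $\theta_1,\dots,\theta_{11}$. The first three have multipliers $(\mu^2,\mu^2)$, $(\mu^{40},\mu^2)$, $(\mu^2,\mu^{40})$. The other eight have multipliers $(\rho\exp(-\gamma),\rho)$ and $(\rho,\rho\exp(-\gamma))$, with $\gamma\in\{1,i,\sqrt2,i\sqrt2\}$.
* **Gates** $g\in\mathbb Z/40$.

The centres of the last 51 letters are equally spaced on the circle of radius $0.95$. Thus the discs $\overline D(p_e,1.045\rho)$ are pairwise disjoint and lie in $D_{0.96}$. Digits and tuning letters are called *ordinary*.

On $V_e=D_{1.04}\times D(p_e,1.04\rho)$ define the model maps
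$$f^0_e(x,y)=\Big(p_e+\lambda_ex,\ \frac{y-p_e}{\tau_e}\Big)\quad(e\text{ ordinary}),$$
$$f^0_g(x,y)=\big(y,\ x+(y-p_g)^2+a_g+t_0\big)\quad(g\text{ a gate}).$$

Throughout, $\varepsilon>0$ is a sufficiently small absolute constant. The constants in $O(\varepsilon)$ are absolute, as are all implied constants in Section 3.

**Definition.** A family $F_a(t,z)=(St,f_{a,t}(z))$, holomorphic for $a\in D^{40}$, $t\in D^k$ and $z$ near $\bigcup\overline V_e$, is *admissible* if the following hold.

**(A1)** $|f_{a,t}-f_e^0|\le\varepsilon$ on each $\overline V_e$.

**(A2)** For each $\nu\le 11$, the map $f_{a,0}$ has a fixed point $o_\nu\in V_{\theta_\nu}$ such that $o_\nu$ and $Df_{a,0}(o_\nu)$ are independent of $a$.

Write the eigenvalues at $o_\nu$ as $\lambda'_\nu$ and $1/\tau'_\nu$, where $(\lambda'_\nu,\tau'_\nu)=(\lambda_{\theta_\nu},\tau_{\theta_\nu})+O(\varepsilon)$. Put $\omega_\nu=(\log\lambda'_\nu,\log\tau'_\nu)$, with principal logarithms.

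**(A3)** There is $C$ such that, for every $Q\ge1$, each point of $D^2$ is within $C/Q$ of a sum $\sum_{\nu=4}^{11}q_\nu(\omega_\nu-\omega_1)$ with integers $|q_\nu|\le CQ$.

The multipliers of the model satisfy (A3). Indeed, for a real quadratic irrational $\gamma$, the numbers $q\gamma$ with $0\le q\le Q$ are $C_\gamma/Q$-dense modulo one.

**Lemma 1.** *There is an admissible family of automorphisms of $\mathbb C^m$, holomorphic in $a\in\mathbb C^{40}$. There is also an absolute $d_0$ such that, for $d\ge d_0$, some affine family of regular polynomial maps of degree $d$ is admissible after a holomorphic change of the coordinate $t$, defined near $\overline D{}^k$.*

*Proof.* Consider
$$f_a(x,y)=\Big(X,\ b_3(X)+b_4(X)y+\sum_g a_g\chi_g(X)\Big),\qquad X=b_1(y)+b_2(y)x.$$
First define the coefficient functions for $s$ near $\overline D(p_e,1.045\rho)$ by
$$(b_1,b_2,b_3,b_4)(s)=\begin{cases}(p_e,\ \lambda_e,\ -p_e/\tau_e,\ 1/\tau_e)&e\text{ ordinary},\\ (s,\ \delta,\ s/\delta+(s-p_e)^2,\ -1/\delta)&e\text{ a gate}.\end{cases}$$
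Let $\chi_g$ be $1$ on the disc of $g$ and $0$ on the other discs. This gives the model with $t_0=0$, exactly on ordinary pieces and up to $O(\delta)$ on gates. Fix $\delta$ small.

By Runge's theorem, approximate these functions by polynomials, keeping their 1-jets at both coordinates of the fixed points of the eleven maps $f^0_{\theta_\nu}$. We get a polynomial family that satisfies (A2) and (A3) and is within $\varepsilon/4$ of the model for $|a|\le3$.

If we instead approximate $b_2,b_4$ by exponentials of polynomials, each $f_a$ is an automorphism. Then $(St,f_{a+t_0\mathbf 1}(z))$, with $\mathbf1=(1,\dots,1)$, proves the first assertion.

For the second, take the polynomial family and let $d_0=\max(44,\,2+\max_a\deg f_a)$. For $d\ge d_0$, add to $f_a$ a small nonzero multiple of $(Q(x),Q(y))$, where $Q$ has degree $d$ and vanishes to second order at the coordinates just mentioned. We keep the error below $\varepsilon/2$. The map
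$$F_a(t,z)=\Big(\big(\mu t_{i+1}+\delta' t_{i+1}^d\big)_i,\ f_{a+t_0\mathbf1}(z)\Big)$$
is regular for $\delta'\ne0$, since its top homogeneous part vanishes only at the origin. As $\delta'\to0$, the Koenigs linearization of $s\mapsto\mu s+\delta's^d$ tends to the identity on $D_2$. For small $\delta'$, applying it in each coordinate $t_i$ makes the family admissible. ∎

We fix an admissible family until the end of Section 6.

## 3. Orbits with a prescribed itinerary

Let $e$ be ordinary. By Rouché's theorem, for $(x_0,y_1)\in D_{1.03}^2$ the relation $f_{a,t}(x_0,y_0)=(x_1,y_1)$ has a unique solution with $y_0\in D(p_e,1.04\rho)$. We write it as
$$x_1=X_e(x_0,y_1),\qquad y_0=Y_e(x_0,y_1).$$
For a gate we do the same after *interchanging the coordinates of the image*. That is, we solve $f_{a,t}(x_0,y_0)=(y_1,x_1)$, for $x_0\in D_{1.03}$ and $y_1\in D(p_g,1.03\rho)$. These functions are holomorphic, also in $(a,t)$, and
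$$\begin{aligned}X_e&=p_e+\lambda_ex+O(\varepsilon),&Y_e&=p_e+\tau_ey+O(\varepsilon),\\ X_g&=x+(y-p_g)^2+a_g+t_0+O(\varepsilon),&Y_g&=y+O(\varepsilon).\end{aligned}\tag{1}$$

A *word* is a sequence $w=e_1\cdots e_n$ in which only the last letter may be a gate. Put $U_w=D\times D(p_g,\rho)$ if $w$ ends in the gate $g$, and $U_w=D^2$ otherwise.

An orbit $(S^it,z_i)_{0\le i\le n}$ has *type* $w$ if $z_{i-1}\in D\times D(p_{e_i},1.04\rho)$ for $1\le i\le n$. Write $z_i=(x_i,y_i)$, except that $z_n=(y_n,x_n)$ after a gate. Given $(x_0,y_n)\in U_w$, the orbits of type $w$ are the solutions of
$$x_i=X_{e_i}(x_{i-1},y_i),\qquad y_{i-1}=Y_{e_i}(x_{i-1},y_i),\tag{2}$$
with base point $S^{i-1}t$ in the $i$-th pair of equations. By (1) and Cauchy's estimates, (2) is a fixed point equation for a $2\rho$-contraction of the closed unit polydisc in the unknowns $(x_i,y_i)_{0<i<n}$. Hence there is exactly one such orbit, and these intermediate points lie in $D_{0.96}^2$. This defines holomorphic functions
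$$x_n=X_w(x_0,y_n;a,t),\qquad y_0=Y_w(x_0,y_n;a,t).$$
For the empty word put $X=x$ and $Y=y$. When $t$ is omitted, it is zero.

**Lemma 2.**

(a) *$X_w$ and $Y_w$ are within $O(\varepsilon)$ of the corresponding functions for the model.*

(b) *If $w$ has length $n$ and ends in a gate, then*
$$X_w|_t-X_w|_{t=0}=(S^{n-1}t)_0+O(\varepsilon\mu^n|t|),\qquad Y_w|_t-Y_w|_{t=0}=O(\varepsilon|t|).$$

(c) *There is a holomorphic branch $Z_w=(\log\partial_xX_w,\log\partial_yY_w)$ with*
$$Z_w=\sum_{e_i\ \mathrm{ordinary}}(\log\lambda_{e_i},\log\tau_{e_i})+O(\varepsilon|w|).$$
*For fixed $a$, its oscillation on $U_w$ is $O(\varepsilon)$, and $Z_{uv}=Z_u+Z_v+O(\varepsilon)$.*

(d) *Fix $a$, a word $uv$ with no gate in $u$, and a point of $U_{uv}$. There is $Z_*=Z_{uv}+O(1)$ such that, at this point, every word $w=u\theta_1^{n_1}\cdots\theta_{11}^{n_{11}}v$ satisfies*
$$Z_w=Z_*+\sum_\nu n_\nu\omega_\nu+O\big(2^{-\min_\nu n_\nu/2}\big).$$

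*Proof.* (a) The two contractions differ by $O(\varepsilon)$.

(b) Compare the orbits $z_i$ and $z'_i$ with the same boundary data and base points $t$ and $0$. By the Schwarz lemma, the change of base point alters the error terms in (1) at step $i$ by $O(\varepsilon\mu^i|t|)$. Put $M=\max_{i<n}\mu^{-i}|z_i-z_i'|$. Since $2\rho/\mu<1/4$, (2) gives $M\le M/2+O(\varepsilon|t|)$. Thus $M=O(\varepsilon|t|)$. Now apply (1) at the gate.

(c) Let $(\xi,\eta)$ be the junction point of an orbit of type $uv$. Then $\xi=X_u(x,\eta)$ and $\eta=Y_v(\xi,y)$. Differentiation gives
$$Z_{uv}(x,y)=Z_u(x,\eta)+Z_v(\xi,y)-\log\big(1-\partial_yX_u(x,\eta)\,\partial_xY_v(\xi,y)\big)\,(1,1).\tag{3}$$
The two derivatives in the last term vanish in the model. By (a) and Cauchy's estimates they are $O(\varepsilon)$. Induction on the length now gives the branch and the first formula.

For a word $w=eue'$ without a gate, (3) gives
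$$Z_w(x,y)=Z_u(\xi,\eta)+\text{const}+O(\varepsilon),$$
where now $(\xi,\eta)$ is within $1.04\rho$ of $(p_e,p_{e'})\in\overline D{}^2_{0.95}$. By the Schwarz lemma, $\operatorname{osc}Z_w\le\frac12\operatorname{osc}Z_u+O(\varepsilon)$. Hence the oscillation is $O(\varepsilon)$. Formula (3) extends this to words ending in a gate and gives the last assertion.

(d) Let $\theta=\theta_\nu$ and $o=o_\nu$. It suffices to prove, uniformly in the words $u',v'$ and the evaluation point, that
$$Z_{u'\theta^{r+1}v'}-Z_{u'\theta^rv'}=\omega_\nu+O(2^{-r/2}).\tag{4}$$
Indeed, summing these errors shows that $Z_w-\sum n_\nu\omega_\nu$ converges at the stated rate as $\min n_\nu\to\infty$, to a limit within $O(1)$ of $Z_{uv}$.

By (c) we may assume $s=\lfloor r/2\rfloor\ge1$. Split $u'\theta^rv'=u''v''$ in the middle of the block $\theta^r$. Compare (2) with the constant orbit $o$. Inside the block, the distance from a point to $o$ is at most half the larger of the distances for its two neighbours. So the junction points of $u''v''$ and of $u''\theta v''$ are within $O(2^{-s})$ of $o$.

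If a word $w'$ ends in $\theta^s$, then by (c)
$$X_{w'}(x,\cdot)-X_{\theta^s}(0,\cdot)=O(2^{-s})\quad\text{on }D.$$
By Cauchy's estimates there is thus a number $\sigma$, independent of the words, such that $\partial_yX_{u''}$ and $\partial_yX_{u''\theta}$ equal $\sigma+O(2^{-s})$ at the junctions. Moreover $Z_{u''}(x,\cdot)$, $Z_{v''}(\cdot,y)$ and $\partial_xY_{v''}(\cdot,y)$ are uniformly Lipschitz on $D_{0.96}$. By (3), the left side of (4) is therefore
$$Z_\theta(o)-\log\big(1-\sigma\,\partial_xY_\theta(o)\big)(1,1)+O(2^{-s}).$$
To identify the constant, use the words $\theta^r$ at the point $o$. With $B=Df_{a,0}(o)$ we have $\partial_yY_{\theta^r}(o)=1/(B^r)_{22}$ and $\partial_xX_{\theta^r}(o)=\det B^r/(B^r)_{22}$. Since $B$ is nearly diagonal, the ratios of consecutive terms tend to $\tau'_\nu$ and $\lambda'_\nu$. So the constant is $\omega_\nu$. ∎

Call a holomorphic function on $D(p_g,\rho)$ a *fold* if it equals $(\xi-p_g)^2+\text{const}+O(\varepsilon)$. On $D(p_g,\rho/2)$ a fold has second derivative $2+O(\varepsilon)$ and a unique critical point, which is $p_g+O(\varepsilon)$. If two folds differ by $c+O(\eta)$ with $c$ constant, then their critical points differ by $O(\eta)$ and their critical values by $c+O(\eta)$. This follows by interpolating linearly between them.

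For a gate $g$ and words $u,v$ made of digits, consider
$$h_{u,v}(\xi;a)=X_{ug}(0,\xi;a)-Y_v(\xi,0;a).$$
By Lemma 2(a) this is a fold. Its critical value is holomorphic on $D^{40}$ and satisfies
$$\Theta_{u,v}(a)=a_g+\text{const}+O(\varepsilon).\tag{5}$$

**Lemma 3 (gap lemma).** *Given $a\in D^{40}$, a gate $g$ and $n\ge1$, there are digit words $u,v$ with*
$$n\le|u|,|v|\le(1+O(\varepsilon))n+O(1),\qquad \Theta_{u,v}(a)=O(\mu^{1.9n}).$$
*For these words, $\partial_xX_{ug}$ and $\partial_yY_v$ are $O(\mu^{1.9n})$ at all points and all parameters.*

*Proof.* Put $\lambda=\partial_xX_{ug}(0,p_g)$ and $\tau=\partial_yY_v(p_g,0)$. For a digit $e$ we have $X_{eug}(0,\xi)=X_{ug}(p_e+O(\varepsilon),\xi)$, and similarly for $Y_{ve}$. Lemma 2(c) gives
$$\Theta_{eu,v}=\Theta_{u,v}+\lambda(p_e+O(\varepsilon)),\qquad \Theta_{u,ve}=\Theta_{u,v}-\tau(p_e+O(\varepsilon)).$$
These extensions multiply $\lambda$, respectively $\tau$, by $\rho(1+O(\varepsilon))$.

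Start with empty words. We maintain the conditions
$$|\Theta|\le0.8(|\lambda|+|\tau|),\qquad\min(|\lambda|,|\tau|)\ge0.99\rho\max(|\lambda|,|\tau|),$$
which hold initially. Suppose $|\lambda|\ge|\tau|$; the other case is symmetric. We extend $u$ by one digit, which preserves the second condition.

If $|\Theta|\le0.9|\lambda|$, choose $p_e$ within $1.49\rho$ of $-\Theta/\lambda$. The new $|\Theta|$ is at most $1.5\rho|\lambda|<0.8\cdot1.98\rho|\lambda|$. Otherwise choose $p_e$ within $1.49\rho$ of the point of modulus $0.9$ in the direction of $-\Theta/\lambda$. The new $|\Theta|$ is at most $|\Theta|-0.9|\lambda|+1.5\rho|\lambda|\le0.8|\tau|$. In both cases the first condition persists.

By Lemma 2(c) and the second condition, $|u|=(1+O(\varepsilon))|v|+O(1)$. Stop when the shorter word has length $n$. The remaining bounds follow from Lemma 2(c), since $\rho=\mu^2$. ∎

## 4. Simulating a sequence of Hénon maps

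An *instruction* is a triple $I=(\alpha,\beta,c)\in\mathbb C\times\mathbb C^*\times\mathbb C$. Its *size* is $\max(|\alpha|,|\beta|,|\beta|^{-1},|c|)$. We call $(0,1,0)$ the *idle* instruction and $(1,\frac14,0)$ the *test* instruction. A *program* is a sequence $(I_j)_{j\ge j_0}$ in which $I_j=(\alpha_j,\beta_j,c_j)$ has size at most $j$.

Put $W_e=D^k\times D\times D(p_e,1.04\rho)$ for ordinary letters and $W_g=D^k\times D\times D(p_g,\rho/4)$ for gates. An orbit *follows* a sequence of letters if its successive points lie in the corresponding sets $W_e$. The norm of a linear form in $t$ is the sum of the moduli of its coefficients.

**Proposition 4.** *Let $j_0$ be sufficiently large. To every program one can assign a parameter $a\in D^{40}$ and, for $j\ge j_0$, words $w_j$ ending in a gate with $|w_j|\to\infty$, linear forms $\ell_j(t)$, and holomorphic maps $\Psi_j,G_j:\Delta_j\to\mathbb C^m$, with the following properties.*

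**(P1)** *$\|\ell_j-t_{\lfloor j/2\rfloor}\|\le1/4$, and $\ell_j$ depends only on the instructions $I_i$ with $i\le j+1$. The map $G_j$ has the form $(t,x,y)\mapsto(t,y,y')$ and is within $j^{-2}$ of*
$$H_j(t,x,y)=\big(t,\ y,\ \alpha_j(y^2+\ell_j(t))+\beta_jx+c_j\big).$$

**(P2)** *$\Psi_j$ is injective, and $F_a^{|w_j|}\circ\Psi_j=\Psi_{j+1}\circ G_j$ on $G_j^{-1}(\Delta_{j+1})$. Orbits starting in $\Psi_j(\Delta_j)$ follow $w_j$, at distance at least $\rho/20$ from the boundaries of the sets $W_e$.*

**(P3)** *For each $J\ge j_0$ there is $L$, independent of the program, with this property. Suppose $I_J,\dots,I_{J+L}$ are test instructions, $(t,x,y)\in\Delta_J$, $|t|\le1$ and $|y|\ge\max(|x|,20)$. Then the orbit of $\Psi_J(t,x,y)$ does not follow $w_Jw_{J+1}\cdots$.*

**(P4)** *If a sequence of programs agrees with a given program on longer and longer initial segments, then for each $j$ their maps $\Psi_j,G_j$ converge locally uniformly to those of the given program. Moreover $a\to0$ as $j_0\to\infty$, uniformly in the program.*

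*Proof.* Apart from those in $O(\varepsilon)$, implied constants may now depend on the family and on $m$. They never depend on $j$, $j_0$ or the program.

Let $N_j$ be the least integer $\ge(11/10)^j$ with $N_j\equiv\lfloor j/2\rfloor\pmod k$; there is no congruence if $k=0$. Set
$$s_j=\mu^{N_j/2},\qquad r_j=\mu^{N_j/20},\qquad g_j=j\bmod40.$$
Up to a shift of time, the orbit will be in gate $g_j$ at time $N_j$, and we observe it there at scale $s_j$.

Put $\alpha'_j=\alpha_j$ if $|\alpha_j|\ge j^{-5}$, and $\alpha_j'=j^{-5}$ otherwise. Add idle instructions at $j_0-2$ and $j_0-1$. Starting from $a^{(j_0-3)}=0$, we carry out Steps 1–3 at each stage $j\ge j_0-2$. All choices are made by a fixed rule that uses only the instructions $I_i$ with $i\le j$.

**Step 1: a near tangency.** Apply Lemma 3 to $a^{(j-1)}$, $g_j$ and $n=\lceil N_j/36\rceil$. We get digit words $u_j,v_j$ and a fold $h_j$, with critical point $\zeta_j(a)$ and critical value $\Theta_j(a)$. Since $1.9/36>1/20$,
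$$\Theta_j(a^{(j-1)})=O(r_j),\qquad \partial_xX_{u_jg_j}=O(r_j),\qquad \partial_yY_{v_j}=O(r_j).\tag{6}$$
Let $A_j=1+O(\varepsilon)$ be the value of $\frac12h_j''(\zeta_j)$ at $a^{(j-1)}$. Define
$$L_j=\frac{A_js_j^2\beta_j}{\alpha'_js_{j-1}},\qquad L'_j=\frac{A_js_j^2}{\alpha'_js_{j+1}},\qquad\gamma_j=\frac{A_js_j^2c_j}{\alpha'_j}.$$

**Step 2: tuning the derivatives** (for $j\ge j_0-1$). We choose a word
$$w_j=v_{j-1}\,\theta_1^{n_1}\cdots\theta_{11}^{n_{11}}\,u_j\,g_j$$
of length $N_j-N_{j-1}$ such that, at the parameter $a^{(j-1)}$ and the point $(\zeta_{j-1},\zeta_j)$,
$$\partial_xX_{w_j}=L_j\big(1+O(N_j^{-1/2})\big),\qquad\partial_yY_{w_j}=L'_{j-1}\big(1+O(N_j^{-1/2})\big).\tag{7}$$

To see that this is possible, write $N=N_{j-1}$. The two digit words have total length $(\frac7{120}+O(\varepsilon))N$. So $\sum n_\nu$ must be a prescribed integer of size $(\frac1{24}+O(\varepsilon))N$.

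Let $Z^\dagger=(\log L_j,\log L'_{j-1})$. The size bounds on instructions give
$$\operatorname{Re}Z^\dagger/\log\mu=(\tfrac35,\tfrac9{20})N+O(\log j).$$
Take $Z_*$ from Lemma 2(d). Both coordinates of $\operatorname{Re}Z_*/\log\mu$ equal $(\frac7{60}+O(\varepsilon))N$. Hence
$$\frac{\operatorname{Re}(Z^\dagger-Z_*)}{\log\mu}=\big((11.6,\ 8)+O(\varepsilon)\big)\frac N{24}.$$
The point $(11.6,8)$ is interior to the triangle with vertices $(2,2)$, $(40,2)$, $(2,40)$. Up to $O(\varepsilon)$, these vertices are $\operatorname{Re}\omega_\nu/\log\mu$ for $\nu=1,2,3$.

First set $n_\nu=\lceil2\sqrt N\rceil$ for $\nu\ge4$. The length condition and the equation $\sum n_\nu\operatorname{Re}\omega_\nu=\operatorname{Re}(Z^\dagger-Z_*)$ then have a real solution $n_1,n_2,n_3$, each positive and comparable to $N$. Round these to integers with the same sum. Now $Z^\dagger-Z_*-\sum n_\nu\omega_\nu$ is bounded modulo $(2\pi i\mathbb Z)^2$.

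By (A3), applied a bounded number of times, we can reduce this error to $O(N^{-1/2})$. In doing so we change each of $n_4,\dots,n_{11}$ by at most $\sqrt N$, and compensate in $n_1$. All $n_\nu$ remain at least $\sqrt N$, so Lemma 2(d) gives (7).

**Step 3: adjusting the parameter.** As soon as $w_i$ and $w_{i+1}$ have been chosen, define
$$\Phi_i(\xi_-,\xi,\xi_+;a,t)=X_{w_i}(\xi_-,\xi;a,S^{N_{i-1}+1}t)-Y_{w_{i+1}}(\xi,\xi_+;a,S^{N_i+1}t).$$
Here $\xi_-,\xi,\xi_+$ lie in the discs of radius $\rho$ about the centres of $g_{i-1},g_i,g_{i+1}$, and $|t|<s_{i-1}^{-2}$. The orbit of type $w_i$ with data $(\xi_-,\xi)$ ends at $(\xi,X_{w_i})$. The orbit of type $w_{i+1}$ with data $(\xi,\xi_+)$ starts at $(\xi,Y_{w_{i+1}})$. **So the two orbits join exactly when $\Phi_i=0$.**

Since $w_i$ ends in $u_ig_i$ and $w_{i+1}$ begins with $v_i$, (6) gives
$$\Phi_i(\xi_-,\xi,\xi_+;a,0)=h_i(\xi;a)+O(r_i)\tag{8}$$
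uniformly. Let $\xi_i^*(a)$ be the critical point of the fold $\Phi_i(\zeta_{i-1}(a),\cdot\,,\zeta_{i+1}(a);a,0)$. For $i\ge j_0$ put
$$\Gamma_i(a)=\Phi_i\big(\xi^*_{i-1}(a),\xi^*_i(a),\xi^*_{i+1}(a);a,0\big).$$
This function is available at stage $i+2$. By (8),
$$\xi_i^*=\zeta_i+O(r_i),\qquad\Gamma_i=\Theta_i+O(r_i)\qquad\text{on }D^{40}.\tag{9}$$

We choose $a^{(j)}$ to solve forty equations, indexed by $j-39\le i\le j$:
$$\begin{cases}a_{g_i}=0&\text{if }i<j_0-2,\\ \Gamma_i(a)=\gamma_i&\text{if }j_0\le i\le j-2,\\ \Theta_i(a)=0&\text{otherwise.}\end{cases}$$
Each gate occurs once. By (5), (9) and Cauchy's estimates, the system, ordered by gates, has derivative $\mathrm{Id}+O(\varepsilon)$ on $D_{1/2}^{40}$.

At $a^{(j-1)}$ all the equations hold, except possibly those with $i=j$ and $i=j-2$. These have errors $O(r_{j-2})$, by (6), (9) and $\gamma_i=O(i^6s_i^2)$. The contraction principle gives a solution with
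$$|a^{(j)}-a^{(j-1)}|=O(r_{j-2}).$$
For large $j_0$ all these parameters stay in $D_{1/4}^{40}$, so the induction continues.

Let $a=\lim a^{(j)}$. Then $a-a^{(j)}=O(r_{j-1})$. For $j\ge j_0$, the equation $\Gamma_j=\gamma_j$ still holds at $a^{(j+39)}$. Since $1.1^{38}>30$,
$$\Gamma_j(a)=\gamma_j+O(r_{j+38})=\gamma_j+O(s_j^3).\tag{10}$$

**Step 4: the rescaled equation.** By Lemma 2(b), at all parameters,
$$\Phi_j|_t-\Phi_j|_{t=0}=s_j^2\big(t_{N_j}+O(\varepsilon|t|)\big).\tag{11}$$
Define $\ell_j$ to be $(A_js_j^2)^{-1}\partial_t\Phi_j$, evaluated at $t=0$, the parameter $a^{(j)}$ and the point $(\zeta_{j-1},\zeta_j,\zeta_{j+1})$. It is determined at stage $j+1$, and $\|\ell_j-t_{N_j}\|=O(\varepsilon)$. This proves the assertions about $\ell_j$ in (P1).

From now on we use the limit parameter $a$. Substitute
$$\xi_-=\xi^*_{j-1}+s_{j-1}x,\qquad\xi=\xi^*_j+s_jy,\qquad\xi_+=\xi^*_{j+1}+s_{j+1}y'.\tag{12}$$
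Suppose these three points are within $\rho/2$ of their gate centres, and $|t|\le j$. We claim that
$$\begin{aligned}\frac{\Phi_j}{A_js_j^2}={}&(1+E_1)y^2+\ell_j(t)+E_2|t|\\&+\frac{(1+E_3)\beta_jx+c_j-(1+E_4)y'}{\alpha'_j}+O\Big(\frac{1+|y|}{N_j}\Big),\end{aligned}\tag{13}$$
where $|E_i|\le1/10$. We also claim that $E_i=O(N_j^{-1/2})$ when $|x|,|y|,|y'|\le j^4$.

First take $x=y'=0$ and $t=0$, and expand in $\xi$ about $\xi_j^*$. The constant term is given by (10).

For the linear term, note that by Lemma 2(c), $Z_{w_j}$ and $Z_{w_{j+1}}$ are $O(N_j)$-Lipschitz in $a$. As $N_jr_{j-2}=o(N_j^{-1/2})$, (7) remains valid at the limit parameter. Replacing $\zeta_{j\pm1}$ by $\xi^*_{j\pm1}$ therefore changes the fold that defines $\xi_j^*$ by
$$O\big(|L_j|r_{j-1}+|L'_j|r_{j+1}\big)=O\big(j^6s_j\mu^{N_j/200}\big).$$
Here the second term is the larger one, and its exponent is $\frac9{20}+\frac{11}{200}=\frac12+\frac1{200}$. By Cauchy's estimate, $\partial_\xi\Phi_j(\xi^*_{j-1},\xi_j^*,\xi^*_{j+1})$ obeys the same bound. So the linear term is absorbed in the last error of (13).

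The second derivative in $\xi$ is $2+O(\varepsilon)$ throughout the disc. By (8) it is $2A_j+O(r_{j-2}+j^4s_j)$ for $|y|\le j^4$. This gives both bounds for $E_1$.

Next vary $\xi_-$ and $\xi_+$. They occur only in $X_{w_j}$ and $Y_{w_{j+1}}$, respectively. By Lemma 2(c), the logarithms of the relevant derivatives have oscillation $O(\varepsilon)$, and they are uniformly Lipschitz on our discs. Integrating these derivatives and using (7) gives the terms in $x$ and $y'$, with both bounds for $E_3$ and $E_4$.

Finally vary $t$. Formula (11) gives $E_2=O(\varepsilon)$. It holds for $|t|<s_{j-1}^{-2}$. Hence, after division by $s_j^2$, the part of (11) that is nonlinear in $t$ is $O(s_{j-1}^2|t|^2)$. The linear part is uniformly Lipschitz in $(\xi_-,\xi,\xi_+,a)$. This gives the finer bound for $E_2$ and proves the claim.

**Step 5: conclusion.** Fix $(t,x,y)\in\Delta_j$ and multiply (13) by $\alpha'_j$. By Rouché's theorem, $\Phi_j=0$ has exactly one solution with $|y'|<j^4$. It is holomorphic in $(t,x,y)$ and satisfies
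$$y'=\alpha'_j(y^2+\ell_j(t))+\beta_jx+c_j+O(j^4N_j^{-1/2}).$$
Put $G_j(t,x,y)=(t,y,y')$. Replacing $\alpha'_j$ by $\alpha_j$ costs $O(j^{-3})$, so (P1) holds.

Let $\Psi_j(t,x,y)$ be the initial point of the orbit of type $w_j$ with base point $S^{N_{j-1}+1}t$ and data $(\xi_-,\xi)$ given by (12). An initial point determines its orbit, so $\Psi_j$ is injective. The identity in (P2) is the equation $\Phi_j=0$. Along these orbits the base point is close to zero and the $x$-coordinate lies in $D_{0.96}$. By (1), the $y$-coordinate is within $0.97\rho$ of $p_e$ at ordinary letters and within $\rho/8$ of $p_g$ at the gate. This proves (P2).

For (P3), suppose the orbit does follow $w_Jw_{J+1}\cdots$. Write its $x$-coordinate just after the gate that ends $w_j$ as $\xi_j^*+s_jy_j$, and put $y_{J-1}=x$. Then $y_J=y$. These coordinates are within $\rho/2$ of the gate centres, so $|y_j|\le1/s_j$, and they satisfy $\Phi_j=0$. For a test instruction, (13) shows that
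$$|y_j|\ge\max(|y_{j-1}|,20)\quad\Longrightarrow\quad|y_{j+1}|\ge|y_j|^2/2.$$
Hence $|y_{J+L}|\ge10^{2^L}$. But $\log(1/s_{J+L})=O(1.1^{J+L})$. This is a contradiction when $L$ is large in terms of $J$.

For (P4), two programs that agree through index $J$ have the same stages through $J$. Their limit parameters therefore differ by $O(r_{J-1})$. Once the words up to $w_{j+2}$ are fixed, $\Psi_j$ and $G_j$ depend continuously on $a$. Finally, $|a|=O(r_{j_0-4})$. ∎

## 5. What programs can do

Let $q=2\max(k,1)$. Fix a multiple $j_0\ge100$ of $q$ for which Proposition 4 holds. A *finite program ending at $J$* is an initial segment $(I_j)_{j_0\le j<J}$ of a program, where $J$ is a multiple of $q$.

Call a holomorphic map $P:\mathbb C^m\to\mathbb C^m$ *programmable* if for all $R,\eta>0$ there is $M$ with the following property. Every finite program ending at $J\ge M$ can be extended, by at most $M$ instructions of size at most $M$, to a finite program ending at some $J'$ such that, for every continuation,
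$$|H_{J'-1}\circ\dots\circ H_J-P|\le\eta\quad\text{on }\Delta_R.$$
Compositions of programmable maps are programmable.

**Lemma 5.** *The maps*
$$(t,\beta x+c,\beta'y+c'),\qquad(t,x+\alpha y^2,y),\qquad(t,x+\ell(t),y)$$
*are programmable, for $\beta\beta'\ne0$ and any linear form $\ell$. The same holds with the roles of $x$ and $y$ interchanged.*

*Proof.* For even $j$, the pair $H_{j+1}\circ H_j$ sends $(x,y)$ to $(x',y')$, where
$$x'=\alpha_j(y^2+\ell_j(t))+\beta_jx+c_j,\qquad y'=\alpha_{j+1}(x'^2+\ell_{j+1}(t))+\beta_{j+1}y+c_{j+1}.$$
Taking $\alpha_j=\alpha_{j+1}=0$ gives the maps of the first kind exactly. In particular, idle pairs give the identity and may be inserted freely.

Place the pair $(b,1,0),(0,1,0)$ at indices $j,j+1$, between dilations of $(x,y)$ by $\kappa$ and $1/\kappa$. The result is
$$x\mapsto x+b\kappa y^2+b\kappa^{-1}\ell_j(t).\tag{14}$$
With $b=\alpha/\kappa$ and $\kappa$ large, this approximates the map of the second kind.

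For the third kind, assume $k\ge1$. Let $r$ be the linear form that remains to be added, initially $\ell$. Let $r_i$ be a coefficient of $r$ of largest modulus. After at most $k$ idle pairs, apply (14) with $j/2\equiv i\pmod k$ and $b=r_i\kappa$. This adds $r_i\ell_j(t)+r_i\kappa^2y^2$ to $x$. By (P1), the new remainder $r-r_i\ell_j$ is determined by the instructions already chosen, and
$$\|r-r_i\ell_j\|\le\|r\|-\tfrac34|r_i|\le\Big(1-\frac3{4k}\Big)\|r\|.$$
Repeating this with small $\kappa$ gives any required accuracy. The number of rounds and $\kappa$ can be chosen in terms of $\ell,R,\eta$ alone.

To interchange $x$ and $y$, use the second instruction of the middle pair instead of the first. ∎

**Lemma 6.** *Let $E\subset\mathbb C^m$ be compact and $T\notin\widehat E$. There is a programmable polynomial automorphism $P$ preserving $t$ such that*
$$P(E)\subset\{|x|,|y|<1/8\},\qquad P(T)\in\{|y|>|x|+20\}.$$

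*Proof.* We use the Poisson bracket in $(x,y)$, with $t$ as a parameter. By Lemma 5, the Hamiltonian flows of $x,y,x^3,y^3,t_ix,t_iy$, at all complex times, are programmable. They generate a group $\mathcal G$ of programmable polynomial automorphisms.

These Hamiltonians generate the Lie algebra $\mathbb C[t,x,y]$. Indeed, $\{x^3,y\}$ and $\{x,y^3\}$ give $x^2$ and $y^2$. Brackets with these turn any monomial in $x,y$ into all others of the same degree. The identity $\{x^n,y^3\}=3nx^{n-1}y^2$ raises the degree. Finally, $\{t_ix,h\}=t_i\partial_yh$ introduces all monomials in $t$.

We use the following standard fact [Fo, §4.8]. If a vector field lies in the Lie algebra generated by some complete holomorphic fields, then its time-one map is a uniform limit of compositions of their flows, on any compact set on which its flow exists up to time one. Thus $\mathcal G$ approximates the time-one maps of all polynomial Hamiltonians in this sense.

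In the plane $\{t=t(T)\}$, the complement of $\widehat E$ is connected, since by the maximum principle it has no bounded component. Join $T$ in this complement to $(t(T),0,y_*)$, where $y_*$ is large. Each point of the path lies in a ball on which some polynomial $Q$ satisfies $|Q-2|<1/2$, while $|Q|<1/2$ on $\widehat E$. Replace the path by a polygon in the same plane, each edge of which lies in one such ball.

For a given edge, let $h(x,y)$ be the linear Hamiltonian whose time-one map translates along it. By Runge's theorem, choose a polynomial $\chi$ close to $0$ on $\overline D$ and close to $1$ on $\overline D(2,2/3)$. The time-one map of $\chi(Q)h$ is then as close as we wish to the identity near $\widehat E$, and to the translation near the initial vertex.

Composing over the edges, we find an element of $\mathcal G$ that moves points of $E$ by less than $1$ and sends $T$ within distance $1$ of $(t(T),0,y_*)$. Follow it by a small dilation of $(x,y)$, depending only on $E$. For large $y_*$ this gives $P$. ∎

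## 6. Prescribing the shape

Call a continuous map $\varphi:E\to\mathbb C^m$ on a compact set *polynomially invertible* if there are polynomial maps $Q_i$ with $Q_i\circ\varphi\to\mathrm{id}$ uniformly on $E$. This property is preserved by restriction and composition. If $E'\subset E$ is compact and $T\in E\setminus\widehat{E'}$, it implies that $\varphi(T)\notin\widehat{\varphi(E')}$: compose a separating polynomial with $Q_i$.

We use the following criterion.

**(∗)** *If $\varphi$ is holomorphic and $|\varphi-\mathrm{id}|\le1/4$ on $\Delta_{R+3}$, then $\varphi$ is polynomially invertible on $\overline\Delta_R$.*

Indeed, for $w\in\Delta_{R+1}$ the map $z\mapsto w+z-\varphi(z)$ is a contraction of $\overline\Delta_{R+2}$. Its fixed point defines a holomorphic inverse of $\varphi$ on $\Delta_{R+1}$, and we take the Taylor polynomials of this inverse.

For the polynomial family of Lemma 1, we now transport $W_e$ and $\Psi_j$ back to the original coordinates. This only replaces $\rho/20$ in (P2) by another positive constant.

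**Theorem 7.** *Suppose the admissible family consists of holomorphic self-maps of $\mathbb C^m$ or $\mathbb P^m$. There is a homothety $\iota$ such that, for every nonempty polynomially convex compact $K\subset\overline\Delta_1$, the parameter $a$ of some program gives a map $F_a$ realizing $\iota(K)$.*

*Proof.* **The initial chart.** Let $\Psi$ be the map $\Psi_{j_0}$ of the program that is always idle. Put
$$\iota(z)=\Psi(0)+\delta z,\qquad B=\delta\,D\Psi(0)^{-1}.$$
For small $\delta>0$ we have $B^{-1}\circ\Psi^{-1}\circ\iota=\mathrm{id}+O(\delta)$ on $\Delta_6$. Fix $\delta$ small. By (P4) there is a multiple $J_0$ of $q$ such that, for every program that is idle before $J_0$, the map $\varphi=\Psi_{j_0}^{-1}\circ\iota$ is defined on $\Delta_5$ and satisfies
$$\varphi(\Delta_5)\subset\Delta_{1/20},\qquad|B^{-1}\varphi-\mathrm{id}|\le1/4.$$
By (∗), $\varphi$ is polynomially invertible on $\overline\Delta_2$. None of these choices depends on $K$.

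Write $\varphi_j=G_{j-1}\circ\dots\circ G_{j_0}\circ\varphi$ wherever this is defined. As long as $\varphi_i(z)\in\Delta_i$ for all $i\le j$, (P2) shows that the orbit of $\iota(z)$ follows $w_{j_0}\cdots w_{j-1}$ and then arrives at $\Psi_j(\varphi_j(z))$.

**Idle and test instructions.** For an idle instruction, $H_j$ interchanges $x$ and $y$. We have $\sum_{j\ge j_0}j^{-2}<1/50$. So the composition of an even number of consecutive idle maps $G_j$ is within $1/50$ of the identity on $\Delta_4$.

For a test instruction, $G_j$ maps the box
$$\mathcal B=\{|t|\le1/20,\ |x|\le1/4,\ |y|\le1/4\}$$
into itself, because $\frac3{16}+j^{-2}<\frac14$. It is polynomially invertible there, by (∗) applied to $H_j^{-1}\circ G_j$.

**The points to be expelled.** Choose distinct points $T_1,T_2,\ldots\in\Delta_2\setminus K$ whose set of accumulation points is $\partial K$. The sets
$$K_n=K\cup\{T_i:i>n\}$$
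are compact, and $T_n\notin\widehat{K_n}$. To see this, take a polynomial $Q$ with $Q(T_n)=1$ and $|Q|<1/2$ on $K$. Only finitely many $T_i$ with $i>n$ have $|Q(T_i)|\ge1/2$. Multiply a high power of $Q$ by a polynomial that vanishes at those points and equals $1$ at $T_n$.

**The induction.** We construct finite programs ending at $J_0<J_1<\cdots$, each extending the previous one. For *every continuation* of the $n$-th, the following will hold.

- (i) $\varphi_j(K_n)\subset\Delta_j$ for $j\le J_n$. Moreover $\varphi_{J_n}$ is polynomially invertible on $K_n$ and maps it into $\mathcal B$.
- (ii) If $n\ge1$, the orbit of $\iota(T_n)$ does not follow $w_{j_0}w_{j_0+1}\cdots$.

For $n=0$, take the idle program ending at $J_0$.

Suppose the $(n-1)$-th finite program has been chosen. Continue it by idle instructions forever, and call the result $\mathbf I^\circ$. Since the errors are summable, its maps $\varphi_j^\circ$ converge uniformly on $K_{n-1}$, along even $j$, to a map $\varphi_\infty$. This limit is $\varphi^\circ_{J_{n-1}}$ followed by a holomorphic map within $1/50$ of the identity on $\Delta_4$. So it is polynomially invertible. We can therefore apply Lemma 6 to $E=\varphi_\infty(K_n)$ and $T=\varphi_\infty(T_n)$. Let $P$ be the resulting automorphism.

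Consider all programs that agree with $\mathbf I^\circ$ before a multiple $J$ of $q$. Uniformly over these programs,
$$\sup_{K_{n-1}}|\varphi_J-\varphi_\infty|\to0\qquad(J\to\infty).\tag{15}$$
Indeed, fix a large even $j$. Both $|\varphi_J-\varphi_j|$ and $|\varphi_j^\circ-\varphi_\infty|$ are at most $\sum_{i\ge j}i^{-2}$, while $|\varphi_j-\varphi_j^\circ|\to0$ as $J\to\infty$ by (P4).

Choose $\eta$ small in terms of $P$, $E$ and $T$. Take $M$ from the programmability of $P$ on $\Delta_4$, and then take $J$ very large. Follow $\mathbf I^\circ$ up to $J$ and append the instructions that approximate $P$, ending at $J'$.

The number and the sizes of these instructions are bounded independently of $J$, and $\|\ell_j\|\le5/4$. By (P1), for large $J$ the map
$$G=G_{J'-1}\circ\dots\circ G_J$$
is therefore defined on $\Delta_4$ and is within $2\eta$ of $P$. Its values and all intermediate values lie in $\Delta_J$. Together with (15), this gives, for every continuation:

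* $\varphi_{J'}(K_n)\subset\mathcal B$;
* $\varphi_{J'}(T_n)$ lies in $\Delta_{J'}$ and satisfies $|t|\le1/20$ and $|y|\ge\max(|x|,20)$;
* $\varphi_{J'}$ is polynomially invertible on $K_n$, by (∗) applied to the idle stretch and to $P^{-1}\circ G$.

Finally append enough test instructions for (P3) to apply at $J'$, ending at a multiple $J_n$ of $q$. They preserve (i), and (P3) gives (ii).

**Conclusion.** Take the infinite program so constructed, and its parameter $a$. By (i) and (P2), all orbits starting in $\iota(K)$ follow the sequence $w_{j_0}w_{j_0+1}\cdots$. They stay at a fixed positive distance from the boundaries of the sets $W_e$. In particular they are uniformly bounded.

The gaps between gates tend to infinity, so this sequence is not eventually periodic. As the sets $W_e$ are pairwise disjoint, so are the sets $F_a^n(\iota(K))$.

Suppose the iterates were equicontinuous at a point of $\iota(\partial K)$. Then all nearby orbits would follow the same sequence. These include the orbit of some $\iota(T_n)$, contrary to (ii). Hence $\iota(\partial K)\subset J(F_a)$. ∎

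## 7. Proofs of the main results

*Theorems A and B.* Apply Theorem 7 to the families of Lemma 1, and replace $F_a$ by $\iota^{-1}\circ F_a\circ\iota$. ∎

*Theorem C.* Take the degree $d$ family of Lemma 1 with $m=2$. It is within $\varepsilon/2$ of the model. We may assume that the errors in the forty polynomials $\chi_g$ sum to less than $\varepsilon/4$. Let $\mathcal U$ be a small neighbourhood of $f_0$ among endomorphisms of $\mathbb P^2$.

Write $f\in\mathcal U$ as $(P_1/P_0,P_2/P_0)$, with $P_0$ close to $1$. The eleven fixed points persist. By Hermite interpolation, small changes of $P_1,P_2$ keep these points fixed and vary their eigenvalues freely.

Among the eight vectors $\omega_\nu-\omega_1$, $\nu\ge4$, those associated with $\gamma\in\{1,i\}$ form a real basis $b_1,\dots,b_4$ of $\mathbb C^2$. The other four, $b'_1,\dots,b'_4$, are close to $\sqrt2b_1,\dots,\sqrt2b_4$. After an arbitrarily small change of $f$, each $b_l'-\sqrt2b_l$ is a rational combination of $b_1,\dots,b_4$. The group generated by the eight vectors then contains $b_l$ and $n\sqrt2\,b_l$ for all $l$, for some integer $n\ge1$. Thus (A3) holds.

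Perturb $\chi_g$ slightly to a polynomial $\tilde\chi_g$ of degree at most $d$ that vanishes to second order at the $y$-coordinates of the new fixed points. If $\mathcal U$ is small, the family
$$f_a=f+\Big(0,\ \sum_ga_g\tilde\chi_g(y)/P_0\Big)$$
is admissible, and $f_a$ is an endomorphism of $\mathbb P^2$ of degree $d$ for small $a$. By (P4), taking $j_0$ large makes the parameters of all programs as small as we wish. The proof of Theorem 7 uses global iterates only at these parameters. It therefore gives maps arbitrarily close to $f$ that realize a homothetic copy of $K$. ∎

*Corollary D.* After a rescaling, Theorems A and B applied to the hull of $\overline\Omega$ show that (a) implies (c) and (d). The implications (c)⇒(b)⇒(e) and (d)⇒(e) are immediate.

Assume (e). The iterates are uniformly bounded on $\overline\Omega$. Being entire, they are uniformly bounded on its polynomial hull. So the interior of the hull lies in the Fatou set, and its component containing $\Omega$ equals $\Omega$. This is (a). ∎

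*Corollary E.* Choose a smooth defining function $u$ for $W$ that equals $1$ outside a compact set. For large $C$, the function
$$\psi(z)=u(\operatorname{Re}z)+C\sum_i(\operatorname{Im}z_i)^2$$
is strictly plurisubharmonic on $\mathbb C^m$, and $0$ is a regular value. The compact set $\{\psi\le0\}$ is polynomially convex, because polynomial and plurisubharmonic hulls in $\mathbb C^m$ coincide [Hö, Theorem 4.3.4]. Its interior $\{\psi<0\}$ deformation retracts onto $W$ by shrinking $\operatorname{Im}z$. Rescale and apply Theorem A. ∎
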